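\documentclass[12pt]{amsart}
\usepackage{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}{Lemma}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\En}{\mathcal{E}}
\newcommand{\Sq}{\mathcal{S}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\meas}{meas}

\begin{document}

\title[Uniform density and exceptional sets]{Uniform density and exceptional sets for values of generic indefinite forms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We bound the measure of the set of indefinite forms whose values miss a given real number throughout a long range of scales. For ternary quadratic forms, general or diagonal, this has two applications. (a) For almost every form, the values at integer vectors of size at most $T$ are $T^{-3/5+\eps}$-dense in any bounded interval once $T$ is large. (b) The forms that fail to approximate a given number at the optimal rate make up a set of Hausdorff codimension at least $1/2$.

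The second moment method stops at the exponent $1/2$ in (a) and gives no positive codimension in (b). Both results extend to forms of degree $d\geq 2$ in $n>d$ variables.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{The Oppenheim problem for generic forms}
Let $F$ be a nondegenerate indefinite quadratic form in $n\geq 3$ variables that is not proportional to a rational form. Margulis \cite{Mar} proved that $F(\Z^n)$ is dense in $\R$. The quantitative problem is to estimate
$$m_F(\xi,T)=\min\{|F(x)-\xi| : x\in\Z^n,\ 0<|x|\leq T\}.$$
About $T^{n-2}$ of these values fall in a unit interval, so one expects $m_F(\xi,T)\leq T^{2-n+\eps}$ for typical $F$. For individual ternary forms the known rates are much weaker, see \cite{LM, LMWY}.

For a fixed target $\xi$ and almost every $F$, the expected exponent was obtained by Ghosh, Gorodnik and Nevo \cite{GGN} for $n=3$, and by Athreya and Margulis \cite{AM} in general. The exceptional set depends on $\xi$, so these results do not say how dense the values of any one form are. Density is measured by
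$$M_F(H,T)=\max_{|\xi|\leq H}m_F(\xi,T).$$
Bourgain \cite{Bo} studied this quantity for the forms
\begin{equation}\label{diag}
x_1^2+\alpha x_2^2-\beta x_3^2,\qquad \alpha,\beta>0.
\end{equation}
For fixed $\alpha$ and almost every $\beta$ he obtained $M_F(H,T)\leq T^{-1/2+\eps}$ on the Lindel\"of hypothesis, and a smaller exponent unconditionally. Ghosh and Kelmer \cite{GK} proved the exponent $1/2$ for almost every form in the space of all indefinite ternary forms. Kelmer and Yu \cite{KY} obtained half of the expected exponent for any number of variables, and for certain families of higher degree.

The loss of one half is inherent in a second moment argument. For $n=3$, Chebyshev's inequality shows at best that an interval of length $\delta$ is missed with probability $O(1/(\delta T))$, and there are $1/\delta$ intervals to consider. We show that this barrier can be passed, even within the two-parameter family \eqref{diag}.

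\subsection{Missing a target at many scales}
Let $n>d\geq 2$. Let $\V$ be a vector space of real forms of degree $d$ in $n$ variables that contains $x_1^d,\dots,x_n^d$, equipped with Lebesgue measure. Let $\V^\circ$ be the open set of those $F\in\V$ that have a nonsingular real zero with no vanishing coordinate. It contains every nondegenerate indefinite quadratic form in $\V$, and every diagonal form with nonzero coefficients that takes both signs. Put
$$\rho=\frac{n(n-2)}{n-1},$$
and note that $\rho>n-d$.

\begin{theorem}\label{main}
Every $F_*\in\V^\circ$ has a neighbourhood $\mathcal N$ with the following property. For each $\eps>0$ there is $C>0$ such that
$$\meas\big\{F\in\mathcal N : |F(x)-\xi|>C|x|^{d-n}\text{ for all }x\in\Z^n,\ S\leq |x|\leq T\big\}\ll_{\eps,H} T^\eps\Big(\frac ST\Big)^{\rho}$$
whenever $1\leq S\leq T$ and $|\xi|\leq H$.
\end{theorem}

For ternary quadratic forms, the choice $S\asymp 1/\delta$ shows that an interval of length $\delta$ is missed with probability $O(T^\eps(\delta T)^{-3/2})$. This leads to the following density theorem.

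\begin{corollary}\label{dense}
Let
$$\lambda<\lambda_*:=\frac{(n-d)\rho}{n-d+\rho}.$$
For almost every $F\in\V^\circ$ and every $H>0$ we have $M_F(H,T)\leq T^{-\lambda}$ for all sufficiently large $T$. In particular,
$$M_F(H,T)\leq T^{-3/5+\eps}\qquad (T\geq T_0(F,H,\eps))$$
for almost every indefinite ternary quadratic form, and for the form \eqref{diag} with almost every $(\alpha,\beta)$.
\end{corollary}

We always have $\lambda_*>(n-d)/2$. As far as we know, no exponent above $1/2$ was previously available for either family of ternary forms, even conditionally.

\subsection{The exceptional set}
Now fix the target. For given $x$, the forms in a bounded subset of $\V$ with $|F(x)-\xi|<\delta$ have measure $O(\delta|x|^{-d})$. By the Borel--Cantelli lemma, the set
$$E(\xi,\lambda)=\big\{F\in\V^\circ : |x|^\lambda|F(x)-\xi|\to\infty\text{ as }|x|\to\infty,\ x\in\Z^n\big\}$$
has full measure in $\V^\circ$ if $\lambda>n-d$. For smaller $\lambda$ one may ask how thin it is. A second moment bound at a single scale gives at best the codimension $(n-d-\lambda)/(d+\lambda)$, which vanishes at the optimal exponent. In fact the codimension stays positive.

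\begin{corollary}\label{dim}
For $\xi\in\R$ and $0<\lambda\leq n-d$ we have
$$\dim_{\rm H}E(\xi,\lambda)\leq\dim\V-\frac{\rho}{d+\lambda}.$$
In particular, $\liminf_{|x|\to\infty}|x|^{n-d}|F(x)-\xi|$ is finite for all $F\in\V^\circ$ outside a set of Hausdorff codimension at least $(n-2)/(n-1)$.
\end{corollary}

Thus the form \eqref{diag} is $O(1/|x|)$ at infinitely many integer vectors, unless $(\alpha,\beta)$ lies in a set of dimension at most $3/2$. This holds, for example, for almost all pairs whose decimal expansions omit the digit $7$, with respect to the natural measure on such pairs.

\subsection{Outline of the proof of Theorem \ref{main}}
Consider \eqref{diag}. For each $x$, the equation $F(x)=\xi$ defines a line in the $(\alpha,\beta)$-plane. The vectors of size $X$ give $N\asymp X^3$ lines, and we want $(\alpha,\beta)$ to lie within $L/N$ of one of them, where $L$ is a large constant. Averaging over the coefficients turns a variance into a lattice point count, as in Sarnak's work \cite{Sa}, and suggests a probability of failure of about $1/L$ at each scale.

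To multiply these probabilities, we need the variance conditional on failure at all earlier scales. That means controlling it on tiny squares which we do not get to choose. We do this geometrically. To a square of side $\Delta$ we attach an energy with two parts. The first measures fluctuations in the number of nearly parallel lines, in strips wide enough to contain many of them. The second counts pairs of nearly parallel lines in narrower strips.

When the square is subdivided, terms pass from each part to the other, but no statistic of higher order appears. Up to small losses, the energy behaves like a martingale with an added term $(N\Delta)^{-1/2}$. After multiplication by $(N\Delta)^{1/2}$, a large energy therefore shrinks on average by $B^{-1/2}$ when $\Delta$ is divided by $B$. On the other hand, a square that no line comes near has large normalized energy. Between the scales $S$ and $T$ the side shrinks by $(S/T)^3$, so failure at every scale has probability about $(S/T)^{3/2}$ at most. Number theory enters only once, to bound the energy of the unit square.

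Several ingredients are borrowed. Functions that contract on average were introduced by Eskin, Margulis and Mozes \cite{EMM}. Our passage from contraction to measure and dimension bounds follows Kadyrov, Kleinbock, Lindenstrauss and Margulis \cite{KKLM}. Those functions live on a space of lattices, whereas ours is defined for any arrangement of hyperplanes. Its first part uses the frequency decomposition and orthogonality of the high-low method, which goes back to Roth \cite{Ro}; see \cite{GSW, CPZ}. Its second part is a local version of the Riesz energy in Kaufman's proof of the projection theorem \cite{Ka}.

\subsection{Closing remarks}
We do not reach the expected exponent $n-d$ in Corollary \ref{dense}, and we do not claim that Corollary \ref{dim} is sharp. Our proof varies both $\alpha$ and $\beta$ in \eqref{diag} and keeps $H$ fixed, so it does not contain Bourgain's one-parameter theorem. For large $n$, higher moments become available and should give better density exponents. Corollary \ref{dense} is of most interest for few variables.

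\subsection{Notational conventions}
We write $|\cdot|$ for the maximum norm, $e(x)=e^{2\pi ix}$, and $\widehat m(\zeta)=\int e(-\zeta\cdot v)\dd m(v)$. Throughout,
$$k=n-2,\qquad D=n-1,\qquad \kappa=k/D,$$
so that $\rho=n\kappa$. A dyadic number is one of $1,\frac12,\frac14,\dots$. Implied constants may depend on $\V$, $F_*$, $\eps$, and the constant $C_0$ introduced below.

\section{Proof of Theorem \ref{main}: Reduction to a covering problem}\label{sec2}

To a point $v=(y,\theta)\in\R\times\R^k$ we attach the affine function
$$\ell_v(t)=y+\theta\cdot a+b,\qquad t=(a,b)\in\R^k\times\R.$$
Fix $C_0\geq1$. A \emph{configuration of size} $N\geq1$ consists of a finite set $\Lambda\subset\R^D$, a measure
$$\nu=\frac1N\sum_{v\in\Lambda}w_v\delta_v\qquad(0\leq w_v\leq1),$$
and a positive measure $\nu_0$, subject to two conditions. First, $\Lambda$ and the support of $\nu_0$ lie in $[-C_0,C_0]^D$. Second, $\nu_0$ has a density that is at most $C_0$ everywhere and at least $1/C_0$ on some cube $\{|y|\leq 1/C_0,\ |\theta-\theta^*|\leq 1/C_0\}$.

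Write $\sigma=\nu-\nu_0$. For $A\geq1$, we call the configuration \emph{$A$-regular} if
\begin{align}
\#\{(v,v')\in\Lambda^2 : 0<|v-v'|\leq u\}&\leq AN^2u^D &&(u>0),\label{pairs}\\
\int_{|\zeta|\leq Y}|\widehat\sigma(\zeta)|^2\dd\zeta&\leq A\big(Y^kN^{-\kappa}+Y^DN^{-1}\big)&&(Y\geq1).\label{fourier}
\end{align}
Put $c_0=1/(2DC_0^2)$ and $K=2DC_0$. The geometric part of the proof is the following statement, proved in Section \ref{sec3}.

\begin{prop}\label{cover}
Let $0<\eps<\kappa/2$. There are $B,L\geq2$, depending only on $k$, $C_0$ and $\eps$, with the following property. Let $1\leq j_0\leq j_1$. For each $j_0\leq j\leq j_1$, take an $A$-regular configuration of size $N_j\geq LB^j$ with point set $\Lambda_j$. Then the set of $t$ with $|t|\leq c_0/2$ and
$$|\ell_v(t)|>KB^{-j}\qquad\text{for all }j_0\leq j\leq j_1\text{ and all }v\in\Lambda_j$$
has measure $\ll A(\max_jN_j)^\eps B^{-(\kappa-2\eps)(j_1-j_0)}$.
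\end{prop}

We now build the configurations. After permuting the variables, $F_*$ has a zero $(1,z^*)$ with $z^*\in(\R\setminus\{0\})^D$ at which $\partial F_*/\partial x_n\neq0$. For $F\in\V$ let
$$\Phi(z)=\big(F(1,z),z_1^d,\dots,z_k^d\big).$$
When $F=F_*$, the Jacobian of $\Phi$ at $z^*$ is nonzero. Choose a small closed cube $U$ centred at $z^*$ and disjoint from the coordinate hyperplanes, and a small neighbourhood $\mathcal N'$ of $F_*$. Then $\Phi$ is a bi-Lipschitz diffeomorphism on $U$ with bounded derivatives of each order, uniformly for $F\in\mathcal N'$. Fix a smooth function $0\leq w\leq1$ that is supported in the interior of $U$ and equals $1$ near $z^*$.

Let $X\geq1$. Call $p\in\Z^D$ \emph{admissible} for $q$ if $\gcd(q,p_1,\dots,p_k)=1$. There is no condition on $p_D$. The number of admissible classes modulo $q$ is $n_q=q^D\sum_{g\mid q}\mu(g)g^{-k}$, and we set
$$N=\sum_{X<q\leq2X}n_q\asymp X^n.$$
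Put $\tau_q=\xi q^{-d}$. To each $x=(q,p)$ with $X<q\leq2X$, $p$ admissible and $p/q\in U$, we attach the point
$$v(x)=\Phi(p/q)-(\tau_q,0)$$
with weight $w(p/q)$. This defines $\Lambda$ and $\nu$. Define $\nu_0$ by
$$\int g\dd\nu_0=\frac1N\sum_{X<q\leq2X}n_q\int g\big(\Phi(z)-(\tau_q,0)\big)w(z)\dd z.$$
After shrinking $\mathcal N'$, the support and density conditions hold for $|\xi|\leq H$ and $X\geq X_0(H)$, with a constant $C_0$ independent of $H$. The arithmetic part of the proof is the next statement, proved in Section \ref{sec4}.

\begin{prop}\label{arith}
Let $F\in\mathcal N'$, $|\xi|\leq H$ and $X\geq X_0(H)$. Then the points $v(x)$ are distinct, and the configuration is $A$-regular with $A\ll_{\eps,H}X^\eps$.
\end{prop}

\begin{proof}[Deduction of Theorem \ref{main}]
For $t=(a,b)$ let
$$F_t(x)=F(x)+bx_1^d+a_1x_2^d+\dots+a_kx_{k+1}^d.$$
By construction,
\begin{equation}\label{link}
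F_t(x)-\xi=q^d\,\ell_{v(x)}(t).
\end{equation}
Fix $F\in\mathcal N'$. We use the configurations with $X=X_j=(L_1B^j)^{1/n}$, where the constant $L_1$ is chosen so that $N_j\geq LB^j$. The vectors in the $j$-th configuration satisfy $X_j<|x|\leq C_1X_j$ for a constant $C_1$. If one of them has $|\ell_{v(x)}(t)|\leq KB^{-j}$, then \eqref{link} gives
$$|F_t(x)-\xi|\leq 2^dKL_1X_j^{d-n}\leq C|x|^{d-n}$$
for a suitable $C$ independent of $H$. Let $\mathcal B$ be the set in Theorem \ref{main} with this $C$.

Let $j_0,\dots,j_1$ be the indices $j\geq1$ with $\max(S,X_0(H))\leq X_j\leq T/C_1$. If there are none, then $T\ll_HS$ and the theorem is trivial. Otherwise $B^{j_1-j_0}\gg_H(T/S)^n$, and Propositions \ref{cover} and \ref{arith} give
$$\meas\{t : |t|\leq c_0/2,\ F_t\in\mathcal B\}\ll_H T^{O(\eps)}(S/T)^{\rho}.$$
Choose $\mathcal N$ and $0<c\leq c_0/2$ so that $F_t\in\mathcal N'$ whenever $F\in\mathcal N$ and $|t|\leq c$. Translation invariance and Fubini's theorem give
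$$(2c)^D\meas\mathcal B=\int_{\mathcal N'}\meas\{t : |t|\leq c,\ F_t\in\mathcal B\}\dd F.$$
The theorem follows on renaming $\eps$.
\end{proof}

\section{Proof of Theorem \ref{main}: The energy of a cube}\label{sec3}

In this section we prove Proposition \ref{cover}. The variables $r,s,\eta,\Delta$ are dyadic. Until the last subsection, implied constants do not depend on $B$.

\subsection{Definition of the energy}
Fix an even function $\omega$ on $\R$ such that
$$\int\omega=1,\qquad \operatorname{supp}\widehat\omega\subset[-1,1],\qquad\omega(y)\asymp(1+|y|)^{-2D}.$$
For example, add $(\sin(\pi y/D)/y)^{2D}$ to its translates by $\pm D/2$ and normalize. Write $\omega_u(y)=u^{-1}\omega(y/u)$. For real $0<u\ll u'$ and $|h|\ll u'$ we have the elementary bounds
\begin{equation}\label{omega}
\omega_u*\omega_{u'}\ll\omega_{u'},\qquad \omega_u*\frac{\mathbf 1_{[-u',u']}}{2u'}\ll\omega_{u'},\qquad\omega_{u'}(y+h)\asymp\omega_{u'}(y).
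\end{equation}
Fix a real even Schwartz function $\phi$ with $\widehat\phi=1$ on $[-1,1]$ and $\widehat\phi=0$ outside $[-2,2]$. With $\phi_r(y)=r^{-1}\phi(y/r)$, put $f_1=\phi_1$ and $f_r=\phi_r-\phi_{2r}$ for $r\leq1/2$. Then
$$\phi_s=\sum_{s\leq r\leq1}f_r,\qquad \omega_s=\omega_s*\phi_s,\qquad |f_r|\ll\omega_r.$$
Moreover $\widehat{f_r}(h)=0$ for $|h|\geq2/r$, and also for $|h|\leq1/(2r)$ if $r\leq1/2$. Finally, fix an even, smooth, compactly supported $\chi\geq0$ on $\R^k$ such that $\Xi=\chi*\chi$ satisfies $\Xi(\theta)\geq1$ for $|\theta|\leq2+2C_0$.

Let $Q_0=[-\frac12,\frac12)^D$. By a cube we now mean one obtained from $Q_0$ by repeated bisection. If $Q$ has side $\Delta$ and centre $t^Q$, let
$$W_Q(t)=\prod_{i=1}^D\omega_\Delta(t_i-t_i^Q).$$
Fix a configuration of size $N$. For a signed measure $m$ on $[-C_0,C_0]^D$ and a real function $g$, define
$$\Sq_Q(m;g,\eta)=\int_{\R^k}\int_{\R^D}\Big|\int\chi\Big(\frac\theta\eta-u\Big)g(\ell_v(t))\dd m(v)\Big|^2W_Q(t)\dd t\dd u.$$
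Its square root is a seminorm in $m$ and in $g$. Expanding the square gives
\begin{equation}\label{expand}
\begin{split}
\Sq_Q(m;g,\eta)&=\iint\Xi\Big(\frac{\theta-\theta'}\eta\Big)I_Q(g;v,v')\dd m(v)\dd m(v'),\\
I_Q(g;v,v')&=\int g(\ell_v(t))\,g(\ell_{v'}(t))\,W_Q(t)\dd t.
\end{split}
\end{equation}
In the definition of $\Sq_Q$, only a set of $u$ of measure $O(\eta^{-k})$ contributes. The bounded density of $\nu_0$ and the Cauchy--Schwarz inequality therefore give, respectively,
\begin{equation}\label{easy}
\Sq_Q(\nu_0;\omega_s,\eta)\ll\eta^k,\qquad \int\Big|\int g(\ell_v(t))\dd m(v)\Big|^2W_Q(t)\dd t\ll\Sq_Q(m;g,1).
\end{equation}

The energy is built from the quantities
$$G_Q(r,\eta)=\Sq_Q(\sigma;f_r,\eta),\qquad P_Q(r)=\frac1{N^2}\sum_{v\neq v'}w_vw_{v'}\,\Xi\Big(\frac{\theta-\theta'}{r/\Delta}\Big)I_Q(\omega_r;v,v').$$
Thus $P_Q(r)$ is the off-diagonal part of $\Sq_Q(\nu;\omega_r,r/\Delta)$. Suppose that $N\Delta\geq1$, and introduce the thresholds
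$$\eta_\Delta=(N\Delta)^{-1/D},\qquad r_\Delta=\Delta\eta_\Delta,$$
which need not be dyadic. They satisfy
\begin{equation}\label{crit}
\eta_\Delta^k=(Nr_\Delta)^{-1}=(N\Delta)^{-\kappa}\leq1.
\end{equation}
The \emph{energy} of $Q$ is
\begin{equation}\label{energy}
\En_Q=\sum_{r_\Delta\leq r\leq1}\ \sum_{\eta_\Delta\leq\eta\leq1}\Big(\frac r{\eta\Delta}\Big)^\eps G_Q(r,\eta)+\sum_{r<r_\Delta}P_Q(r).
\end{equation}
All its terms are nonnegative. We also need the local density
$$\mathcal M_Q=\iint\omega_\Delta(\ell_v(t))\,W_Q(t)\dd\nu(v)\dd t.$$

\subsection{Comparing the two parts}
The next two lemmas bound $P_Q$ and $G_Q$ in ranges where they do not occur in \eqref{energy}.

\begin{lemma}\label{large}
If $r_\Delta\leq s\leq\Delta$ and $\eta_\Delta\leq\eta\leq1$, then
\begin{equation}\label{low}
\Sq_Q(\sigma;\omega_s,\eta)\ll(\eta\Delta/s)^\eps\En_Q.
\end{equation}
Moreover $P_Q(s)\ll\En_Q+(s/\Delta)^k$ for such $s$, and $\mathcal M_Q\ll1+\En_Q^{1/2}$.
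\end{lemma}

\begin{proof}
Since $\omega_s=\omega_s*\phi_s$, replacing $\phi_s$ by $\omega_s$ convolves the inner integral in $\Sq_Q$ with $\omega_s$ in the variable $b$. By Cauchy--Schwarz and $\omega_s*\omega_\Delta\ll\omega_\Delta$, we get $\Sq_Q(\sigma;\omega_s,\eta)\ll\Sq_Q(\sigma;\phi_s,\eta)$. Decomposing $\phi_s$ and applying Cauchy--Schwarz again,
$$\Sq_Q(\sigma;\phi_s,\eta)\ll\sum_{s\leq r\leq1}(r/s)^\eps G_Q(r,\eta)\leq(\eta\Delta/s)^\eps\En_Q.$$
This proves \eqref{low}. Taking $\eta=s/\Delta$ and using \eqref{easy}, we obtain
$$P_Q(s)\leq\Sq_Q(\nu;\omega_s,s/\Delta)\ll\En_Q+(s/\Delta)^k.$$
The case $s=\Delta$ and the second bound in \eqref{easy} give $\mathcal M_Q^2\ll1+\En_Q$.
\end{proof}

\begin{lemma}\label{small}
If $r<r_\Delta$ and $\eta\leq1$, then $G_Q(r,\eta)\ll\En_Q+(Nr)^{-1}(1+\En_Q^{1/2})$.
\end{lemma}

\begin{proof}
Apply Fourier inversion to both copies of $f_r$ in $I_Q(f_r;v,v')$. The function $\widehat{W_Q}$ is supported in $[-1/\Delta,1/\Delta]^D$, and $r\leq1/2$. Hence the integral vanishes unless there are $h,h'$ with
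$$|h|\geq1/(2r),\qquad|h-h'|\leq1/\Delta,\qquad|h\theta-h'\theta'|\leq1/\Delta.$$
These conditions force $|\theta-\theta'|\leq(2+2C_0)r/\Delta$. Consequently
$$\Xi\Big(\frac{\theta-\theta'}\eta\Big)|I_Q(f_r;v,v')|\ll\Xi\Big(\frac{\theta-\theta'}{r/\Delta}\Big)I_Q(\omega_r;v,v').$$
By \eqref{expand}, \eqref{easy} and $\omega_r\ll1/r$, it follows that
\begin{align*}
G_Q(r,\eta)&\ll\Sq_Q(\nu+\nu_0;\omega_r,r/\Delta)\\
&\ll P_Q(r)+\frac1{Nr}\iint\omega_r(\ell_v(t))W_Q(t)\dd\nu(v)\dd t+\Big(\frac r\Delta\Big)^k.
\end{align*}
The first term is at most $\En_Q$, and the third is at most $(Nr)^{-1}$ by \eqref{crit}. Averaging over shifts of $b$ in $[-\Delta,\Delta]$ and using \eqref{omega}, we see that the double integral is $\ll\mathcal M_Q$. Lemma \ref{large} completes the proof.
\end{proof}

\subsection{Subdividing a cube}

\begin{lemma}\label{drift}
Let $B\geq2$ be a power of $2$, and let $Q$ have side $\Delta$ with $N\Delta\geq B$. Then, as $Q'$ runs over the subcubes of side $\Delta'=\Delta/B$,
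$$B^{-D}\sum_{Q'}\En_{Q'}\ll B^\eps\big(\En_Q+(N\Delta')^{-\kappa}\big).$$
\end{lemma}

\begin{proof}
Write $\eta'=\eta_{\Delta'}=B^{1/D}\eta_\Delta$ and $r'=r_{\Delta'}=B^{-\kappa}r_\Delta$. By \eqref{omega},
\begin{equation}\label{average}
B^{-D}\sum_{Q'}W_{Q'}\ll W_Q.
\end{equation}
In particular, the average of $G_{Q'}(r,\eta)$ is $\ll G_Q(r,\eta)$. We split $\En_{Q'}$ into three parts.

\emph{The terms $G_{Q'}(r,\eta)$ with $r\geq r_\Delta$.} Since $\eta\geq\eta'\geq\eta_\Delta$, the term $G_Q(r,\eta)$ occurs in $\En_Q$, with a weight smaller by the factor $B^\eps$. The contribution is $\ll B^\eps\En_Q$.

\emph{The terms $G_{Q'}(r,\eta)$ with $r'\leq r<r_\Delta$.} Here $(Nr)^{-1}\leq(N\Delta')^{-\kappa}\leq1$. Lemma \ref{small} therefore gives $G_Q(r,\eta)\ll\En_Q+(N\Delta')^{-\kappa}$. The weights of these terms sum to
$$\ll\Big(\frac{r_\Delta}{\eta'\Delta'}\Big)^\eps=\Big(\frac{r_\Delta}{r'}\Big)^\eps\leq B^\eps,$$
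so this contribution is also acceptable.

\emph{The terms $P_{Q'}(r)$ with $r<r'$.} We first claim that
\begin{equation}\label{smooth}
I_Q(\omega_r;v,v')\ll I_Q(\omega_s;v,v')\qquad\text{if }r\leq s\leq\Delta\text{ and }|\theta-\theta'|\geq\frac s{2\Delta}.
\end{equation}
Indeed, for any $u,u'\in[-s,s]$ the equations $\theta\cdot a+b=u$ and $\theta'\cdot a+b=u'$ have a solution with $|(a,b)|\ll\Delta$. Translation by this solution changes $W_Q$ by a bounded factor, so
$$I_Q(\omega_r;v,v')\ll\int\omega_r(\ell_v(t)+u)\,\omega_r(\ell_{v'}(t)+u')\,W_Q(t)\dd t.$$
Averaging over $u,u'$ and using \eqref{omega} proves \eqref{smooth}.

Now let $r<r'$, so that $Br<\Delta\eta'\leq\Delta$. Given $v\neq v'$, let $s$ be the least dyadic number in $[r,Br]$ with $|\theta-\theta'|\leq s/\Delta$. If there is none, let $s=Br$. In both cases
$$\Xi\Big(\frac{\theta-\theta'}{r/\Delta'}\Big)\ll\Xi\Big(\frac{\theta-\theta'}{s/\Delta}\Big).$$
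Moreover, either $s=r$ or \eqref{smooth} applies. Together with \eqref{average}, this gives
$$B^{-D}\sum_{Q'}P_{Q'}(r)\ll\sum_{r\leq s\leq Br}P_Q(s).$$
Sum over $r<r'$. Each $s<\Delta\eta'$ occurs $O(\log B)$ times. The terms with $s<r_\Delta$ belong to $\En_Q$. There are $O(\log B)$ other values of $s$, and to these we apply Lemma \ref{large}. The total is
$$\ll(\log B)^2\En_Q+(\log B)(\eta')^k,$$
which is acceptable by \eqref{crit}.
\end{proof}

\subsection{Empty cubes}
Call a cube $Q$ of side $\Delta$ \emph{empty} if $Q\subset[-c_0,c_0]^D$ and $|\ell_v(t)|\geq\Delta$ for all $t\in Q$ and $v\in\Lambda$.

\begin{lemma}\label{empty}
There are constants $L_0\geq1$ and $c_1>0$ such that every empty cube with $N\Delta\geq L_0$ satisfies $\En_Q\geq c_1$.
\end{lemma}

\begin{proof}
Let $J$ be a large power of $2$. Put $s=\Delta/J$ and $L_0=J^D$, so that $s\geq r_\Delta$. For $t\in Q$ and $|\theta|\leq C_0$ we have $|\theta\cdot a+b|\leq1/(2C_0)$. The lower bound on the density of $\nu_0$ therefore gives
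$$\int\omega_s(\ell_v(t))\dd\nu_0(v)\gg1\qquad(t\in Q).$$
Since $Q$ is empty, $\omega_s(\ell_v(t))\ll J^{-1}\omega_\Delta(\ell_v(t))$ for $t\in Q$ and $v\in\Lambda$. Write $\nu_0=\nu-\sigma$ and average over $Q$, on which $W_Q\gg\Delta^{-D}$. By \eqref{easy} and Lemma \ref{large},
$$1\ll J^{-1}\mathcal M_Q+\Sq_Q(\sigma;\omega_s,1)^{1/2}\ll J^{-1}+J^{\eps/2}\En_Q^{1/2}.$$
The implied constants do not depend on $J$. Fixing $J$ large enough proves the lemma.
\end{proof}

\subsection{The unit cube}
Regularity is used only in the following lemma.

\begin{lemma}\label{initial}
An $A$-regular configuration satisfies $\En_{Q_0}\ll AN^{-\kappa+\eps}$.
\end{lemma}

\begin{proof}
Here $\Delta=1$, and both thresholds equal $N^{-1/D}$. We use the bound $W_{Q_0}(t)\ll\prod_{i\leq k}\omega(a_i)$.

Suppose that $|\theta-\theta'|\ll r$. Integrating first in $b$ and then in each $a_i$, we obtain from \eqref{omega} that $I_{Q_0}(\omega_r;v,v')\ll\omega_r(y-y')$. Thus \eqref{pairs} gives
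$$P_{Q_0}(r)\ll\frac Ar\sum_{i\geq0}2^{-2Di}(2^ir)^D\ll Ar^k.$$
The sum over $r<N^{-1/D}$ is $\ll AN^{-\kappa}$.

Next let $r,\eta\geq N^{-1/D}$. Plancherel's theorem in $b$ and $u$ gives
$$G_{Q_0}(r,\eta)\ll\int_{|h|\leq2/r}\iint\big|\widehat\sigma(h,ha+\vartheta/\eta)\big|^2|\widehat\chi(\vartheta)|^2\prod_{i\leq k}\omega(a_i)\dd\vartheta\dd a\dd h.$$
For fixed $h$, put $R=\max(|h|,1/\eta)$. By \eqref{omega}, the variable $\zeta'=ha+\vartheta/\eta$ has density
$$\ll\prod_{i\leq k}\omega_R(\zeta_i')\ll R^{-k}(1+|\zeta'|/R)^{-2D}.$$
We have $1\leq R\leq2N^{1/D}$. By \eqref{fourier}, each range in which $R$ varies by at most a factor $2$ contributes
$$\ll AR^{-k}\sum_{i\geq0}2^{-2Di}\big((2^iR)^kN^{-\kappa}+(2^iR)^DN^{-1}\big)\ll A\big(N^{-\kappa}+R/N\big)\ll AN^{-\kappa}.$$
Hence $G_{Q_0}(r,\eta)\ll AN^{-\kappa}\log(2N)$. The weights in \eqref{energy} sum to $O(N^{\eps/D})$, and the lemma follows.
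\end{proof}

\subsection{Iteration}
We now prove Proposition \ref{cover}. Regard $Q_0$ as a probability space. Let $\mathcal F_j$ be generated by the cubes of side $B^{-j}$, and let $Q_j(t)$ be the one containing $t$. Write $\En^{(i)}$ for the energy of the $i$-th configuration. For $0\leq j\leq j_1$ define
$$Z_j(t)=\sum_{\max(j,j_0)\leq i\leq j_1}2^{j-i}(N_iB^{-j})^\kappa\,\En^{(i)}_{Q_j(t)}.$$
Lemma \ref{initial} gives $Z_0\ll A(\max_iN_i)^\eps$. For $j<j_1$, Lemma \ref{drift} applies to every term of $Z_{j+1}$ and gives
$$\mathbb E(Z_{j+1}\mid\mathcal F_j)\leq C_2B^\eps\big(B^{-\kappa}Z_j+1\big),$$
where $C_2$ does not depend on $B$. Fix a power of two $B\geq2/c_0$ with $B^\eps\geq2C_2$, and put $\gamma=B^{2\eps-\kappa}<1$. Then
\begin{equation}\label{contract}
\mathbb E(Z_{j+1}\mid\mathcal F_j)\leq\tfrac12\gamma\,(Z_j+B^\kappa).
\end{equation}
In particular $\mathbb EZ_{j_0}\leq\max(Z_0,B^\kappa)$.

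Choose $L\geq\max(2,L_0)$ with $c_1L^\kappa\geq B^\kappa$. For $j\geq j_0$, let $\mathcal A_j\in\mathcal F_j$ be the event that $Q_i(t)$ is empty for the $i$-th configuration, for every $j_0\leq i\leq j$. On $\mathcal A_j$, Lemma \ref{empty} applied to the term $i=j$ shows that $Z_j\geq B^\kappa$. By \eqref{contract},
$$\mathbb E(Z_{j+1}\mathbf 1_{\mathcal A_{j+1}})\leq\mathbb E(Z_{j+1}\mathbf 1_{\mathcal A_j})\leq\gamma\,\mathbb E(Z_j\mathbf 1_{\mathcal A_j}).$$
Therefore
$$\meas\mathcal A_{j_1}\leq\mathbb E(Z_{j_1}\mathbf 1_{\mathcal A_{j_1}})\leq\gamma^{j_1-j_0}\,\mathbb EZ_{j_0}\ll A(\max_iN_i)^\eps\gamma^{j_1-j_0}.$$
Finally, each $\ell_v$ varies by at most $DC_0B^{-j}$ on a cube of side $B^{-j}$, and $B^{-j}\leq c_0/2$ for $j\geq1$. So the set in Proposition \ref{cover} is contained in $\mathcal A_{j_1}$. \qed

\section{Conclusion of the proof of Theorem \ref{main}: Counting rational points}\label{sec4}

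It remains to prove Proposition \ref{arith}. In this section implied constants may also depend on $H$, and $q,q'$ range over $(X,2X]$.

\subsection{Close pairs}
Let $x=(q,p)$ and $x'=(q',p')$ be distinct vectors of the configuration with $|v(x)-v(x')|\leq u$. Put $z=p/q$ and $z'=p'/q'$. Both vectors are primitive, so $z\neq z'$. We claim that
\begin{equation}\label{close}
|z-z'|\ll u.
\end{equation}
If $z_i=z_i'$ for all $i\leq k$, then admissibility forces $q=q'$. So $\tau_q=\tau_{q'}$, and \eqref{close} holds because $\Phi$ is bi-Lipschitz. Otherwise, for some $i\leq k$,
$$u\geq|z_i^d-(z_i')^d|\gg|z_i-z_i'|\geq(2X)^{-2}.$$
Since $d\geq2$, this gives $|\tau_q-\tau_{q'}|\ll u$, and \eqref{close} follows again. In particular the points $v(x)$ are distinct.

Fix $q,q'$ and let $g=\gcd(q,q')$. By \eqref{close}, the vector $q'p-qp'$ is a nonzero element of $g\Z^D$ of size $O(uX^2)$. There are $O((uX^2/g)^D)$ such elements. Each determines $p$ modulo $q/g$, and so arises from $O(g^D)$ pairs $(p,p')$. Summing over $q,q'$, we find that the number of pairs $(x,x')$ is
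$$\ll X^2(uX^2)^D\asymp N^2u^D.$$
This proves \eqref{pairs} with $A\ll1$.

\subsection{High frequencies}
Let $Y\geq N^{1/D}$. Majorize the indicator function of $\{|\zeta|\leq Y\}$ by a nonnegative function whose Fourier transform is $O(Y^D)$ and is supported in $\{|v|\leq1/Y\}$. The pair count gives
$$\int_{|\zeta|\leq Y}|\widehat\nu(\zeta)|^2\dd\zeta\ll\frac{Y^D}{N^2}\big(N+N^2Y^{-D}\big)\ll\frac{Y^D}N.$$
Also $\int|\widehat{\nu_0}|^2\ll1$ by Plancherel's theorem. This proves \eqref{fourier} for $Y\geq N^{1/D}$.

\subsection{Low frequencies}
For $m=(m',m_D)\in\Z^k\times\Z$, M\"obius inversion gives
$$s_q(m):=\sum_{\substack{p\bmod q\\ p\text{ admissible}}}e\Big(\frac{m\cdot p}q\Big)=q\,\mathbf 1_{q\mid m_D}\sum_{g\mid q,\ g\mid m'}g^k\mu(q/g).$$
Put $c(m)=N^{-1}\sum_q|s_q(m)|$. We claim that for all $Y\geq1$,
\begin{equation}\label{csum}
\sum_{0<|m|\leq Y}c(m)^2\ll(XY)^\eps\big(Y^kN^{-\kappa}+Y^DN^{-1}\big).
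\end{equation}

If $m_D=0$, summing over the multiples $q$ of $g$ gives
$$c(m)\ll X^{-k}\sum_{g\mid m',\ g\leq2X}g^{k-1}.$$
By Cauchy--Schwarz and the divisor bound, these $m$ contribute
$$\ll Y^\eps X^{-2k}\sum_{g\leq2X}g^{2k-2}(Y/g)^k\ll(XY)^\eps Y^kX^{-k-1}.$$
This is acceptable because $n\kappa=k(k+2)/(k+1)<k+1$.

If $m_D\neq0$, there are $O(Y^\eps)$ pairs $(g,q)$ with $g\mid q\mid m_D$, and all of them satisfy $g\leq q\leq Y$. Hence these $m$ contribute
$$\ll Y^\eps X^{-2k-2}\sum_q\sum_{g\mid q}g^{2k}\,\frac Yq\Big(\frac Yg\Big)^k\ll(XY)^\eps Y^DX^{-k-2}.$$
Since $N\asymp X^{k+2}$, this proves \eqref{csum}.

Now let $1\leq Y\leq N^{1/D}$, and write $\zeta=(h,\zeta')$. Apply Poisson summation in $p$ to $\widehat\nu(\zeta)$. As $s_q(0)=n_q$, the zero frequency gives exactly $\widehat{\nu_0}(\zeta)$. Thus
\begin{align*}
\widehat\sigma(\zeta)&=\frac1N\sum_qe(h\tau_q)\sum_{m\neq0}s_q(m)\mathcal I(\zeta,m),\\
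\mathcal I(\zeta,m)&=\int w(z)\,e(-m\cdot z-\zeta\cdot\Phi(z))\dd z.
\end{align*}
We have $Y|\tau_q|\ll X^{n/(n-1)-d}\ll1$. Expanding $e(h\tau_q)$ in a power series, we get
$$\widehat\sigma(\zeta)=\sum_{j\geq0}\frac{(2\pi ih/Y)^j}{j!}\sum_{m\neq0}c_j(m)\mathcal I(\zeta,m),\qquad|c_j(m)|\leq C_3^{\,j}c(m),$$
where $C_3\ll1$ and the $c_j(m)$ do not depend on $\zeta$. By Minkowski's inequality, it suffices to bound
\begin{equation}\label{last}
\int_{|\zeta|\leq Y}\Big|\sum_{m\neq0}\tilde c(m)\mathcal I(\zeta,m)\Big|^2\dd\zeta
\end{equation}
by the right-hand side of \eqref{csum}, for arbitrary coefficients with $|\tilde c(m)|\leq c(m)$.

Let $C_4$ be a large constant. The sum over $|m|\leq C_4Y$ is the Fourier transform of the image under $\Phi$ of the measure
$$w(z)\sum_{0<|m|\leq C_4Y}\tilde c(m)e(-m\cdot z)\dd z.$$
By Plancherel's theorem, a change of variables and Parseval's identity, it contributes $\ll\sum_{0<|m|\leq C_4Y}c(m)^2$ to \eqref{last}.

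For $|m|>C_4Y$ and $|\zeta|\leq Y$, the phase in $\mathcal I(\zeta,m)$ has gradient $\gg|m|$, and its derivatives of each order are $O(|m|)$. Integration by parts gives $\mathcal I(\zeta,m)\ll|m|^{-D-1}$. By Cauchy--Schwarz, these terms contribute
$$\ll Y^D\sum_{|m|>C_4Y}c(m)^2|m|^{-D-1}.$$
Both contributions are acceptable by \eqref{csum}, which in the second case we apply to each range $|m|\asymp2^iY$. Since $Y\ll X^2$, we obtain \eqref{fourier} with $A\ll X^{3\eps}$. On renaming $\eps$, this proves Proposition \ref{arith} and completes the proof of Theorem \ref{main}. \qed

\section{Proof of Corollary \ref{dense}}

Countably many of the neighbourhoods $\mathcal N$ cover $\V^\circ$, so we may fix one of them. We may also fix an integer $H$ and assume that $\lambda>0$. Choose $\lambda<\lambda'<\lambda_*$. For $T=2^i$ put $S=T^{\lambda'/(n-d)}$, so that $1\leq S\leq T$.

Apply Theorem \ref{main} to each of the $O(HT^{\lambda'})$ targets in $T^{-\lambda'}\Z\cap[-H,H]$. The union of the exceptional sets has measure
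$$\ll_H T^{\lambda'+\eps}(S/T)^\rho=T^{\eps-\rho(1-\lambda'/\lambda_*)}.$$
For small $\eps$ this is summable in $i$. By the Borel--Cantelli lemma, almost every $F\in\mathcal N$ avoids these sets for all large $i$. For such $F$ and $i$, each of the targets lies within $CS^{d-n}=CT^{-\lambda'}$ of a value $F(x)$ with $0<|x|\leq T$. Hence
$$M_F(H,2^i)\leq(C+1)2^{-i\lambda'}.$$
Since $M_F(H,T)$ is nonincreasing in $T$ and $\lambda<\lambda'$, the first assertion follows.

For $n=3$ and $d=2$ we have $\rho=3/2$ and $\lambda_*=3/5$. Take $\V$ to be the space of all quadratic forms, or the space of diagonal ones. The conclusion for all $H$ and all $\lambda<\lambda_*$ is unchanged when $F$ is multiplied by a nonzero scalar. By Fubini's theorem it therefore holds for \eqref{diag} with almost every $(\alpha,\beta)$. \qed

\section{Proof of Corollary \ref{dim}}

It suffices to treat the intersection of $E(\xi,\lambda)$ with a compact set $\mathcal K$ in the interior of one of the neighbourhoods $\mathcal N$. Give $\V$ the norm $\|F\|=\max_{|x|=1}|F(x)|$, the maximum being over real $x$. Fix $\eps>0$, and let $C$ be as in Theorem \ref{main}. Then $E(\xi,\lambda)\cap\mathcal K$ is contained in the union, over positive integers $S$, of the sets
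$$E_S=\big\{F\in\mathcal K : |F(x)-\xi|>(C+1)|x|^{-\lambda}\text{ for all }x\in\Z^n\text{ with }|x|\geq S\big\}.$$

Fix $S$, let $T$ be large, and put $\delta=T^{-d-\lambda}$. Suppose that $F\in E_S$ and $\|F'-F\|\leq\delta$. Then $F'\in\mathcal N$, and for $S\leq|x|\leq T$ we have
$$|F'(x)-\xi|>(C+1)|x|^{-\lambda}-\delta|x|^d\geq C|x|^{-\lambda}\geq C|x|^{d-n}.$$
By Theorem \ref{main}, the $\delta$-neighbourhood of $E_S$ has measure
$$\ll_{S,\xi}T^{\eps-\rho}=\delta^{(\rho-\eps)/(d+\lambda)}.$$
Thus $E_S$ has upper box dimension, and hence Hausdorff dimension, at most $\dim\V-(\rho-\eps)/(d+\lambda)$. Taking the union over $S$ and then letting $\eps\to0$ proves the first assertion. The second is the case $\lambda=n-d$. \qed

\end{document}
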